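# Higher Teichmüller components for cusped manifolds and manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be any lattice in $\mathrm{SO}_0(p,1)$, uniform or not, and let $p\ge q+4$. We prove that the connected component of the inclusion in $\mathrm{Hom}(\Gamma,\mathrm{SO}(p,q+1))$ consists of discrete and faithful representations. No condition is imposed at the cusps, and the component can contain Zariski-dense representations. For all $p\ge3$ and $q\ge 1$, we also extend the theorems of Beyrer–Kassel and Benoist–Koszul from closed manifolds to acylindrical manifolds with arbitrary prescribed boundary holonomy.

## 1. Introduction

Fix $p\ge2$ and $q\ge1$. We consider two cases.

* **(O)** $G=\mathrm{SO}(p,q+1)$ acts on $V=\mathbb R^{p,q+1}$. The family $\mathcal M$ consists of the complete connected maximal spacelike $p$-submanifolds of $\mathbb H^{p,q}=\{\langle x,x\rangle=-1\}$.
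* **(L)** $G=\mathrm{SL}(p+1,\mathbb R)$ acts on $V=\mathbb R^{p+1}$. The family $\mathcal M$ consists of the complete hyperbolic affine spheres with centre $0$ and affine mean curvature $-1$.

For a finitely generated group Γ, let $\mathrm{Geom}(\Gamma,G)\subset\mathrm{Hom}(\Gamma,G)$ be the set of discrete and faithful representations that preserve a member of $\mathcal M$.

### Previous results

Suppose that Γ is torsion-free, has no infinite nilpotent normal subgroup, and has **cohomological dimension $p$**. Then $\mathrm{Geom}(\Gamma,G)$ is open and closed. In case (L) this is due to Koszul [K] and Benoist [Be]. In case (O) it is due to Beyrer–Kassel [BK], who also allow torsion. Their work uses [SST] and extends that of Mess [Me] and Barbot [Ba] for $q=1$.

Viaggi [V, Theorems 1 and 2] gave a unified proof using robust families of submanifolds. He also proved closedness up to conjugation for arbitrary Γ [V, Theorem 3].

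The hypothesis on cohomological dimension confines these results on components to closed manifolds. For open manifolds, the best results we know are those of Cooper–Tillmann [CT] in projective geometry, which build on [CLT] and extend work of Marseglia. They prove closedness when Γ contains $\mathbb Z^{p-1}$ with infinite index. When the ends are virtually abelian, they obtain components of the subspace cut out by an eigenvalue condition at the cusps. We know of no corresponding result in case (O) for $p\ge3$.

### New results

Let $N$ be a compact connected smooth aspherical $p$-manifold whose fundamental group Γ has no infinite nilpotent normal subgroup. Call $N$ **acylindrical** if either $N$ is closed, or all of the following hold:

* $p\ge3$;
* the components $\partial_1N,\dots,\partial_kN$ of $\partial N$ are aspherical and $\pi_1$-injective;
* the stabilizers in Γ of two distinct components of $\partial\tilde N$ intersect trivially.

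Put $P_i=\pi_1(\partial_iN)$. For $p\geq 3$, examples include finite-volume hyperbolic manifolds with their cusps truncated, and compact hyperbolic manifolds with geodesic boundary.

**Theorem A.** *Let $N$ be acylindrical, with every $P_i$ virtually abelian, and let $G=\mathrm{SO}(p,q+1)$.*

1. *If $p\ge q+4$, then $\mathrm{Geom}(\Gamma,G)$ is open and closed in the whole space $\mathrm{Hom}(\Gamma,G)$.*
2. *For every $q$, the geometric representations are open and closed among those for which all eigenvalues of all elements of the $P_i$ have modulus $1$.*

**Corollary.** *Let $p\ge q+4$ and let Γ be any lattice in $\mathrm{SO}_0(p,1)$. The component of the inclusion in $\mathrm{Hom}(\Gamma,\mathrm{SO}(p,q+1))$ consists of discrete and faithful representations. If Γ is non-uniform, none of them is a quasi-isometric embedding. For every such $(p,q)$ there are non-uniform Γ for which the component contains Zariski-dense representations.*

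To our knowledge, these are the first components of this kind for non-uniform lattices of $\mathrm{SO}(p,1)$ in a simple group of higher rank.

For $q=0$ the inequality becomes $p\ge4$. This is the threshold between hyperbolic Dehn filling and the local rigidity theorem of Garland–Raghunathan [GR]. A related rigidity of right-angled cusp groups in dimension four appears in [RS]. Proposition 7.1 shows that some restriction on $(p,q)$ is necessary. We do not know whether ours is optimal for every $q$.

The next two theorems hold in both cases (O) and (L).

**Theorem B.** *Let $N$ be acylindrical, and fix any $G$-conjugacy classes $\mathcal C_i\subset\mathrm{Hom}(P_i,G)$. The geometric representations are open and closed in $\{\rho:\rho|_{P_i}\in\mathcal C_i\text{ for all }i\}$.*

The case $\partial N=\emptyset$ is [V, Theorems 1 and 2]. All homology below has coefficients in $\mathbb F_2$.

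**Theorem C.** *Let Γ be finitely generated with no infinite nilpotent normal subgroup. Suppose that Γ has a torsion-free subgroup $P$ such that either*

* *(i) $\mathrm{cd}\,P=p$, or*
* *(ii) $[\Gamma:P]=\infty$ and $H_{p-1}(P)\ne0$.*

*Then $\mathrm{Geom}(\Gamma,G)$ is closed in $\mathrm{Hom}(\Gamma,G)$.*

Case (i) is known. In case (ii), the group $P=\mathbb Z^{p-1}$ was treated for (L) in [CT].

## 2. Preliminaries

We quote three results.

**(F1)** [V, Theorems 3, 3.8, 4.5 and Remark 2.2]. Let Γ be finitely generated with no infinite nilpotent normal subgroup, and let $\rho_n\in\mathrm{Geom}(\Gamma,G)$ converge in $\mathrm{Hom}(\Gamma,G)$. Then there are $g_n\in G$ such that a subsequence of $g_n\rho_ng_n^{-1}$ converges to an element of $\mathrm{Geom}(\Gamma,G)$.

**(F2)** [SST, Theorem 5.3], [Bz], [BH, Corollary 3.3]. Every sequence of pointed members of $\mathcal M$ has $G$-translates that subconverge, smoothly on compact sets, to a pointed member of $\mathcal M$. In case (L) the cones over them converge as well.

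**(F3)** In case (O), every complete connected spacelike $p$-submanifold has the same boundary at infinity as a unique member of $\mathcal M$ [SST]. So a group preserving the former preserves the latter. In case (L), $M\mapsto\Omega=\mathbb R_{>0}M$ is an equivariant bijection from $\mathcal M$ to the set of open convex cones containing no line [CY].

Give $M\in\mathcal M$ its Riemannian distance in case (O), and the Hilbert distance of $\mathbb P(\Omega)\cong M$ in case (L). Then $M$ is a proper geodesic space diffeomorphic to $\mathbb R^p$.

It is *uniformly contractible*: for each $r$ there is $r'$ such that every ball of radius $r$ contracts inside the concentric ball of radius $r'$. This follows from (F2) in case (O), and from convexity of balls in case (L).

A discrete subgroup of $G$ preserving $M$ acts properly on it. This is standard in case (L). In case (O), use the equivariant map $x\mapsto T_xM$ to the Riemannian symmetric space of $G$.

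Parts (a) and (b) of the next lemma are well known.

**Lemma 2.1.** *Let $M$ be a connected $p$-manifold immersed in $\mathbb H^{p,q}$, with complete Riemannian induced metric. Here any $p,q\ge0$ are allowed.*

*(a) For each orthogonal splitting $V=V^+\oplus V^-$ into definite subspaces, $M$ projects diffeomorphically onto $V^+$. In particular $M$ is properly embedded and meets $V^-$ exactly once. Distinct $x,y\in M$ satisfy $\langle x-y,x-y\rangle>0$.*

*(b) $\cosh d(x,y)\le-\langle x,y\rangle$ for all $x,y\in M$.*

*(c) Let $W$ be totally isotropic of dimension $k$. The map $M\to W^*$, $x\mapsto\langle x,\cdot\rangle$, is a submersion. If $M\cap W^\perp$ is nonempty, it is diffeomorphic to $\mathbb R^{p-k}$, and it is a complete spacelike submanifold of the quadric of $W^\perp/W$.*

*Proof.* (a) The projection is a local diffeomorphism that does not decrease lengths. By completeness it is a covering. So $M$ is the graph of a map $V^+\to V^-$ whose differential has norm less than $1$ everywhere.

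(b) By (a), $u=-\langle\cdot,y\rangle$ exceeds $1$ away from $y$. Write $y=u(x)x+y^T+y^N$, with $y^T$ tangent and $y^N$ normal to $M$ in $\mathbb H^{p,q}$. Then
$$|\nabla u|^2=u^2-1-\langle y^N,y^N\rangle\ge u^2-1.$$
Thus $\operatorname{arccosh}u$ has gradient of norm at least $1$. Its descending gradient line from $x$ converges to $y$ and has length at most $\operatorname{arccosh}u(x)$.

(c) The space $(T_xM)^\perp$ is negative definite, so it meets $W$ trivially. This gives the submersion. Each component of $M\cap W^\perp$ is complete and immerses isometrically in the quadric of $W^\perp/W$, a space of signature $(p-k,q+1-k)$. By (a), each component meets a fixed maximal negative subspace of $W^\perp/W$. Two components would therefore give $x\ne y$ with $\langle x-y,x-y\rangle\le0$. ∎

## 3. Closedness

In this section Γ and $P$ are as in Theorem C. Let $S$ be a finite generating set, and let $\rho\in\mathrm{Geom}(\Gamma,G)$ preserve $M\in\mathcal M$. We write $\gamma x$ for $\rho(\gamma)x$.

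Note first that **Γ does not act properly on $\mathbb R^k$ for $k<p$**. This is clear in case (i). In case (ii), $H_{p-1}(\mathbb R^k/P)\neq0$ would force $\mathbb R^k/P$ to be compact, and then $P$ would have finite index.

**Lemma 3.1.** *For every $R$, the set $\Delta_R=\{x\in M:d(x,sx)\le R\text{ for all }s\in S\}$ is compact.*

*Proof.* We first show that $\Delta_R\cap\Gamma K$ is bounded for each compact $K\subset M$. Otherwise $\gamma_jK$ meets $\Delta_R$ for infinitely many distinct $\gamma_j$. By properness, the elements $\gamma_j^{-1}s\gamma_j$ lie in a finite set. Along a subsequence they are independent of $j$ for every $s\in S$. Then the elements $\gamma_j\gamma_1^{-1}$ are central, whereas the centre of Γ is finite.

In case (i) the manifold $M/P$ is compact, and we are done. In case (ii), suppose that $\Delta_R$ is unbounded.

Represent a class $0\ne\alpha\in H_{p-1}(P)=H_{p-1}(M/P)$ by a cycle in the standard complex of $P$. The preimage $Z$ of its support in the universal cover has vertex set $P$ and finitely many orbits of simplices. Let $x\in\Delta_R$. By uniform contractibility, the map $\gamma\mapsto\gamma x$ extends, skeleton by skeleton, to a $P$-equivariant map from $Z$ into the open $R'$-neighbourhood of $Px$. Here $R'>R$ does not depend on $x$.

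Let $Y(x)\subset M/P$ be the image of the open $R'$-neighbourhood of $\Gamma x$. It carries α. It is connected because $R'>R$. It is not relatively compact because $[\Gamma:P]=\infty$. By the first paragraph, we can find three pairwise disjoint such sets $Y_1,Y_2,Y_3$.

Represent α by a closed embedded hypersurface $\Sigma_j\subset Y_j$. For $j=2,3$, the union $\Sigma_1\cup\Sigma_j$ bounds a compact region $K_j$. A compact region whose boundary misses $Y_l$ must miss $Y_l$ entirely. Hence $K_2$ misses $Y_3$, and $K_3$ misses $Y_2$. The mod 2 sum of $K_2$ and $K_3$ has boundary $\Sigma_2\cup\Sigma_3$, so it misses $Y_1$. Thus $K_2$ and $K_3$ agree in $Y_1$.

It follows that $K_2\cap K_3$ is a compact region with boundary exactly $\Sigma_1$. This contradicts $\alpha\ne0$. ∎

**Proposition 3.2.** *In case (O), $\rho(\Gamma)$ preserves no nonzero totally isotropic subspace. In case (L), ρ is irreducible.*

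*Proof.* (O) Let $W\neq 0$ be invariant and totally isotropic. Write $V=W\oplus V'\oplus W'$, with $W'$ isotropic and dual to $W$, and $V'=(W\oplus W')^\perp$. Let $a_t\in G$ act on the three summands by $e^t,1,e^{-t}$. Each $s\in S$ preserves $W$ and $W^\perp$, so $a_t^{-1}sa_t$ is bounded for $t\ge0$.

Fix a maximal negative subspace $V^-$. By Lemma 2.1(a), there is a point $x_t=a_ty_t\in M$ with $y_t$ in the unit sphere of $V^-$. Then
$$\cosh d(x_t,sx_t)\le-\langle y_t,a_t^{-1}sa_ty_t\rangle$$
is bounded. By Lemma 3.1, $x_t$ accumulates at some $x\in M$ as $t\to\infty$. For $w\in W$ we have $\langle x_t,w\rangle=e^{-t}\langle y_t,w\rangle\to0$, so $x\in W^\perp$. Hence Γ acts properly on $M\cap W^\perp\cong\mathbb R^{p-\dim W}$, which is impossible.

(L) Let $W$ be a proper nonzero invariant subspace. If $W$ meets Ω, then Γ acts properly on $\mathbb P(W\cap\Omega)$, a cell of dimension less than $p$. If $W\cap\overline\Omega=\{0\}$, then the annihilator of $W$ meets the open dual cone, and we get the same contradiction there.

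In the remaining case, $W\cap\overline\Omega$ is a nonzero cone in $\partial\Omega$. Take $v$ in its relative interior and $x\in\Omega$. There is $c>1$ such that $cy-sy$ and $c\,sy-y$ lie in $\overline\Omega$ for all $s\in S$ and $y\in\{x,v\}$. The same then holds for $y=x+tv$ with $t\ge0$. So the points $[x+tv]$ lie in one set $\Delta_R$. They converge to the boundary point $[v]$, contradicting Lemma 3.1. ∎

*Proof of Theorem C.* Let $\rho_n\in\mathrm{Geom}(\Gamma,G)$ converge to $\rho_\infty$. By (F1) we may assume that $g_n\rho_ng_n^{-1}\to\rho\in\mathrm{Geom}(\Gamma,G)$.

Suppose that $g_n$ is unbounded. As in [V], pass to a subsequence with $\|g_n\|\to\infty$ and $g_n/\|g_n\|\to\phi$. The image of φ is proper and nonzero, and it is totally isotropic in case (O). It is $\rho(\Gamma)$-invariant because $\phi\rho_\infty(\gamma)=\rho(\gamma)\phi$. This contradicts Proposition 3.2. So $g_n$ is bounded and $\rho_\infty$ is conjugate to ρ. ∎

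## 4. Ends, and the proof of Theorem B

Let $N$ be acylindrical. Each $P_i$ has infinite index in Γ. Otherwise it would meet the stabilizer of every component of $\partial\tilde N$ nontrivially, so $\partial\tilde N$ would be connected. Then $\partial N\to N$ would be a homotopy equivalence, although $\partial N$ is null-homologous in $N$.

Thus Theorem C applies, and **closedness holds in Theorems A and B**.

For openness, fix $\rho\in\mathrm{Geom}(\Gamma,G)$ preserving $M\in\mathcal M$, and put $Q=M/\Gamma$. We only know that $Q$ is homotopy equivalent to $N$, so we must identify its ends. Call $K\subset Q$ a *core* if it is a compact codimension-zero submanifold with connected preimage $\tilde K\subset M$. Cores exhaust $Q$.

**Lemma 4.1.** *If $P'$ has finite index in $P_i$ and $K$ is a core, then $\tilde K/P'$ has exactly one end.*

*Proof.* Both $\tilde K/P'$ and $N'=\tilde N/P'$ are quasi-isometric to the infinite Schreier graph of $P'$ in Γ. So it suffices to treat $N'$. By acylindricity, $\partial N'$ consists of contractible components and one closed component, whose inclusion in $N'$ is a homotopy equivalence. Hence $H_j(\partial N')\to H_j(N')$ is bijective for $j\ge1$. Since $p\ge3$, duality gives $H^1_c(N')\cong H_{p-1}(N',\partial N')=0$. So $N'$ has one end. ∎

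Let $\Sigma_i\subset M/P_i$ be any closed embedded hypersurface representing the nonzero class of $H_{p-1}(P_i)=\mathbb F_2$. Its preimage divides $M\cong\mathbb R^p$ into two closed regions with common boundary. Both are preserved by a subgroup $P'\subset P_i$ of index at most two.

By Lemma 4.1, exactly one of the regions meets $\tilde K$ in a $P'$-cocompact set. This region does not change when $K$ is enlarged, and by uniqueness it is $P_i$-invariant. Call it the **outer side** $M_i$, and put $E_i=M_i/P_i$. The map $E_i\to Q$ is proper by construction. The space $E_i$ is noncompact because $\Sigma_i$ is not null-homologous.

**Lemma 4.2.** *There is a core $K$ such that each component of $M\setminus\tilde K$ lies in exactly one of the regions $\gamma M_i$, indexed by $\gamma P_i\in\bigsqcup_i\Gamma/P_i$, and is disjoint from the others.*

*Proof.* If $N$ is closed, take $K=Q$. Otherwise consider the proper map $\pi:E=\bigsqcup E_i\to Q$. The cycle $\pi(\partial E)$ represents $[\partial N]=0$ in $H_{p-1}(\Gamma)$, so it bounds a finite chain $c$. Choose a core $K$ that contains $c$ and $\pi(\partial E)$ in its interior and has no relatively compact complementary component.

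Over each component $U$ of $Q\setminus K$, the map π is a finite covering of some degree $d_U\ge0$. This degree counts the regions that contain a given component $\tilde U$ of the preimage of $U$. The other regions miss $\tilde U$.

The chain $\pi(E)+c$ is a locally finite mod 2 cycle of top dimension in the connected manifold $Q$. So all the $d_U$ have the same parity. Some $d_U$ is positive because $E$ is noncompact. It remains to exclude $d_U\ge2$.

If $d_U\ge2$, a finite-index subgroup of the stabilizer of $\tilde U$ fixes two elements of $\bigsqcup\Gamma/P_i$. That subgroup is trivial by acylindricity. Since Γ is torsion-free, the stabilizer is trivial. Then the translates of $\tilde U$ are disjoint unbounded open sets with compact frontier. This is impossible, because $\mathbb R^p$ has one end. ∎

The next lemma is a relative form of the Ehresmann–Thurston principle; compare [CLT]. The action of Γ on the source $M$ is always through ρ.

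**Lemma 4.3.** *Let $\rho_n\to\rho$ and let $f:M\to V$ be smooth and ρ-equivariant. Let $h_{i,n}:M_i\to V$ be smooth $\rho_n|_{P_i}$-equivariant maps converging to $f|_{M_i}$ in $C^\infty_{\rm loc}$.*

*(a) There are a core $K'$ and $\rho_n$-equivariant maps $f_n:M\to V$ such that $f_n\to f$ in $C^\infty_{\rm loc}$ and $f_n=h_{i,n}$ on $M_i\setminus\tilde K'$.*

*(b) In case (O), suppose that $f$ and the $h_{i,n}$ are spacelike immersions into $\mathbb H^{p,q}$, and that each $h_{i,n}$ induces a complete metric on $E_i$. Then $\rho_n\in\mathrm{Geom}(\Gamma,G)$ for large $n$.*

*Proof.* (a) By Lemma 4.2, the $h_{i,n}$ determine a $\rho_n$-equivariant map $h_n$ on $M\setminus\tilde K$. Let β be a smooth function on $Q$, equal to $1$ near $K$ and supported in a core $K'$. Choose $\psi\in C_c^\infty(M)$ with $\sum_\gamma\psi(\gamma^{-1}x)=\beta(x)$, and set
$$f_n(x)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}x)\,\rho_n(\gamma)f(\gamma^{-1}x)+(1-\beta(x))h_n(x).$$

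(b) Since $K'$ is compact, $f_n/\sqrt{-\langle f_n,f_n\rangle}$ is a well-defined spacelike immersion for large $n$. Its metric is complete, because outside $K'$ it agrees with the complete metrics on the $E_i$. By Lemma 2.1 it is an embedding. The action of Γ on $M$ is free and proper, so $\rho_n$ is discrete and faithful. Now apply (F3). ∎

*Proof of Theorem B.* Let $\rho_n\to\rho$, with each $\rho_n|_{P_i}$ conjugate to $\rho|_{P_i}$. Orbits of real algebraic actions are locally closed, so orbit maps are open onto their images. We may therefore write $\rho_n|_{P_i}=g_{i,n}\rho|_{P_i}g_{i,n}^{-1}$ with $g_{i,n}\to1$. Apply Lemma 4.3 with $f$ the inclusion and $h_{i,n}=g_{i,n}|_{M_i}$. This settles case (O).

In case (L) we use the convexity-function argument of [K] and [CLT]. On Ω put $\varphi(tx)=-\log t$ for $x\in M$ and $t>0$. The Hessian of $\varphi$ is positive definite. By (F2), there is $r_0>0$ such that $\mathrm{Hess}_x\varphi(v,v)\le r_0^2$ implies $x\pm2v\in\Omega$. In that situation the segment $[x-v,x+v]$ stays within Hilbert distance $\log3$ of $x$.

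Put $\mathrm{dev}(tx)=tf_n(x)$. For large $n$ this is a local diffeomorphism, and $\varphi$ has positive definite Hessian in the affine structure pulled back by dev. Indeed, this holds over $K'$ by convergence, and elsewhere dev is locally an invertible linear map. From now on we use this new affine structure.

There is $r>0$ such that every vector $v$ with $\mathrm{Hess}\,\varphi(v,v)\le r^2$ is the initial velocity of an affine segment defined on $[0,1]$. At points at distance more than $\log 3$ from $\tilde K'$, this follows from the choice of $r_0$. The other points form a compact set modulo $\Gamma\times\mathbb R_{>0}$.

Consequently, if an affine segment $c:[0,1)\to\Omega$ does not extend to $1$, then $(\varphi\circ c)''(s)\ge r^2/(1-s)^2$. Hence
$$\varphi(c(s))\to+\infty\quad\text{as }s\to1.\tag{1}$$

Let $U$ be the open star-shaped domain of the affine exponential map at some point. Take $v,v'\in U$ and $t\in[0,1]$. If the triangle with vertices $0,tv,tv'$ lies in $U$, then the convex function $\varphi\circ\exp$ is bounded above on it by its maximum on $[0,v]\cup[0,v']$. By (1), the set of such $t$ is closed as well as open. So $U$ is convex.

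Suppose that $\exp v_j$ converges in Ω. Then $v_j$ converges to some $v$, because $\mathrm{dev}\circ\exp$ is the restriction of an affine isomorphism. By convexity, $\varphi\circ\exp$ is bounded above on $[0,v)$, so $v\in U$ by (1). Thus $\exp U$ is open and closed, and dev is a diffeomorphism onto a convex cone.

On this cone $e^{-\varphi}$ is positive and homogeneous of degree one, with convex superlevel sets. It is therefore concave, and would be constant on any complete line. Since $\mathrm{Hess}\,\varphi>0$, the cone contains no line. The group Γ acts freely and properly on it through $\rho_n$. By (F3), $\rho_n$ is geometric. ∎

## 5. Abelian groups of rank $p-1$

From now on we are in case (O). Let $\Lambda=\mathbb Z^{p-1}$, and let $\sigma:\Lambda\to G$ send the basis elements to matrices with no negative real eigenvalue. Their principal logarithms are polynomials in these matrices and depend continuously on σ. They define a linear map
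$$L:\mathbb R^{p-1}\to\mathfrak{so}(V)$$
with abelian image $\mathfrak a$, such that $\sigma=\exp L$ on Λ. A vector is fixed by $\sigma(\Lambda)$ if and only if it is killed by $\mathfrak a$. The *weights* of $L$ are its joint eigenvalues $\lambda:\mathbb R^{p-1}\to\mathbb C$. If $e^\lambda$ is positive on Λ, then λ is real.

Call $L$ **spacelike** if some $y\in V$ satisfies $\langle L(X)y,L(X)y\rangle>0$ for all $X\ne0$. This is an open condition on σ. We show that it forces a fixed isotropic vector, and that it holds for the cusp groups of geometric representations.

**Lemma 5.1.** *Let $L$ be spacelike. Suppose that $p\ge q+4$, or that $p\ge3$ and all weights are purely imaginary. Then:*

*(a) exactly one isotropic line is killed by $\mathfrak a$, and it lies in the span $\mathfrak aV$ of the images of the $L(X)$;*

*(b) for some $X\ne0$, all eigenvalues of $L(X)$ are purely imaginary.*

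*Proof.* Write $\operatorname{ind}U$ for the largest dimension of a positive definite subspace of $U$. Split $V$ orthogonally as $V_0\oplus V_e\oplus V_h$. The summands collect the generalized weight spaces of the zero weight, the nonzero imaginary weights, and the remaining weights.

The form pairs the weight λ with $-\lambda$. So $V_h$ has signature $(s,s)$ with $s\le q+1$, and either hypothesis gives $s\le p-3$. Up to sign, there are at most $s$ nonzero forms $\operatorname{Re}\lambda$. This proves (b).

Put $p_0=\operatorname{ind}V_0$ and $p_e=\operatorname{ind}V_e$, so that $p_0+p_e=p-s\ge3$. Let $y$ witness that $L$ is spacelike, and let $y_e$ be its component in $V_e$.

For a generic $X_0$, let $J$ act on the weight-λ part of $V_e\otimes\mathbb C$ by $\lambda(X_0)/|\lambda(X_0)|$. Then $J$ is a real, skew, orthogonal operator commuting with $\mathfrak a$. A product of three commuting skew operators is skew, so $\langle JL(X)y_e,L(X')y_e\rangle=0$ for all $X,X'$. Thus $\mathfrak ay_e\perp J\mathfrak ay_e$, and $\operatorname{ind}(\mathfrak ay_e)\le p_e/2$.

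The space $\mathfrak ay$ is positive definite of dimension $p-1$, and it lies in $\mathfrak aV_0\oplus\mathfrak ay_e\oplus V_h$. Therefore
$$\operatorname{ind}(\mathfrak aV_0)\ge p_0+p_e/2-1>0.\tag{2}$$

Since $\mathfrak a$ acts nilpotently on $\mathfrak aV_0\ne0$, it kills some nonzero $\xi\in\mathfrak aV_0$. Every vector killed by $\mathfrak a$ lies in $V_0$ and is orthogonal to $\mathfrak aV_0$. In particular ξ is isotropic. A second isotropic line killed by $\mathfrak a$ would span with ξ a totally isotropic plane in $V_0$ orthogonal to $\mathfrak aV_0$. That would give $\operatorname{ind}(\mathfrak aV_0)\le p_0-2$, contradicting (2). ∎

The bound is sharp for this lemma. When $p=q+3$, the algebra $\mathfrak{so}(2)\oplus\mathfrak{so}(1,1)^{p-2}$ is spacelike and kills no nonzero vector.

**Lemma 5.2.** *Suppose that, for some $x\in V$, the function $\gamma\mapsto-\langle\sigma(\gamma)x,x\rangle$ on Λ is nonnegative and tends to $+\infty$ as $\gamma\to\infty$. Then $L$ is spacelike.*

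*Proof.* **Setup.** The span $A$ of $\sigma(\Lambda)$ is a commutative algebra containing $\mathfrak a$. It is stable under the adjoint $*$. Put $\ell(a)=-\langle ax,x\rangle=\ell(a^*)$, and let $B=A/\{a:\ell(aA)=0\}$. We work in $B$, where the pairing $\ell(ab)$ is nondegenerate.

In this proof, "weight" means a weight of $L$ acting on $B$. The weights are stable under $\lambda\mapsto-\lambda$. Let $e=e^*$ be the idempotent of the real weights, so that $eB=\prod_{\lambda\text{ real}}B_\lambda$ is a product of local algebras. Let $\varepsilon:B\to\mathbb R$ be the character of weight $0$, with $\varepsilon=0$ if $0$ is not a weight.

Let $B_+$ be the closed convex cone generated by $\sigma(\Lambda)$. It spans $B$, it is Λ-invariant, and $\ell\ge0$ on it. By nondegeneracy it contains no line.

By the Perron–Frobenius theorem, commuting automorphisms of a nonzero closed convex cone containing no line have a common eigenvector in that cone, with positive eigenvalues. For $0\ne b\in B_+$, apply this to the cone $bB\cap B_+$, which spans $bB$, and to its dual cone. The resulting weights are real, so we obtain:

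* **(P1)** a nonzero element of $ebB\cap B_+$;
* **(P2)** a linear form θ on $bB$, nonnegative on $bB\cap B_+$, with $\theta(eb)=\theta(b)>0$.

For (P2), note that $\theta(ab)=\chi(a)\theta(b)$ for a character χ with $\chi(e)=1$, and that $\theta\ne0$.

Suppose now that $L$ is not spacelike.

**Step 1: separation.** For $a\in A$ and $y=ax$ we have
$$\langle L(X)y,L(X)y\rangle=\ell(aa^*L(X)^2).$$
The elements $aa^*$ with $a\in eB$ are dense in the convex cone
$$\mathcal K=\{b\in eB:\ b=b^*,\ \varepsilon(b)\ge0\}.$$
Indeed, in $B_\lambda\times B_{-\lambda}$ with $\lambda\neq0$, we have $(b,b^*)=aa^*$ for $a=(b,1)$. In $B_0$, use the square-root series when $\varepsilon(b)>0$.

So none of the quadratic forms $X\mapsto\ell(bL(X)^2)$, for $b\in\mathcal K$, is positive definite. Separate this convex cone from the open cone of positive definite forms. We obtain linearly independent vectors $X_1,\dots,X_r$, with $r\ge1$, such that $D=\sum_jL(X_j)^2$ satisfies $\ell(bD)\le0$ for all $b\in\mathcal K$.

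Applying this to $e(b+b^*)/2$ shows that $\ell(beD)\le0$ for every $b\in B$ with $\varepsilon(b)\ge0$. Thus $\ell(beD)=-c\,\varepsilon(b)$ for some $c\ge0$. Since $\varepsilon(L(X))=0$, nondegeneracy gives $L(X)eD=0$ for all $X$. Hence
$$eDB=\mathbb R\,eD,\qquad eD^2=0,\qquad\ell(eD)\le0.\tag{3}$$
In particular, every real weight satisfies $\sum_j\lambda(X_j)^2=0$. So it vanishes on $T=\operatorname{span}(X_1,\dots,X_r)$.

**Step 2: growth along $T$.** Let $\nu(X)\in B$ be the nilpotent part of $L(X)$, which is linear in $X$. Fix $0\ne X\in T$. Let $\mu=\max_\lambda\operatorname{Re}\lambda(X)$, and let $e_X$ be the idempotent of the weights attaining this maximum. Let $d=d(X)$ be maximal with $e_X\nu(X)^d\ne0$.

By recurrence in a compact torus, there are $t_k\to\infty$ and $\gamma_k\in\Lambda$ such that $\gamma_k-t_kX\to0$ and $e^{it_k\operatorname{Im}\lambda(X)}\to1$ for every weight. Then
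$$d!\,t_k^{-d}\exp(-\mu t_k)\,\sigma(\gamma_k)\longrightarrow e_X\nu(X)^d,$$
so this limit is a nonzero element of $B_+$.

By (P2), $ee_X\ne0$. So μ is attained by a real weight, and $\mu=0$. The weights are symmetric under sign change, so $e_X=1$. Finally $d(X)\ge1$, because $\ell(\sigma(\gamma_k))\to\infty$.

**Step 3: averaging.** Now let $d\ge1$ be the maximum of $d(X)$ over $T\setminus\{0\}$. All the elements $\nu(X)^d$, for $X\in T$, lie in $B_+$, and they are not all zero. Average them over the unit sphere of $T$, taking the $X_j$ as an orthonormal basis. The average is a nonzero element of $B_+$. So $d$ is even, and the average is a positive multiple of
$$b=\Big(\sum_j\nu(X_j)^2\Big)^{d/2}.$$

Since the real weights vanish on $T$, we have $eb=eD^{d/2}$. This is nonzero by (P2), so $d=2$ by (3). By (P1) and (3), $B_+$ contains a nonzero multiple of $eD$. By (P2) it is a positive multiple. Hence $\ell(eD)\ge0$.

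Now (3) gives $\ell(eDB)=0$, although $eD\ne0$. This contradicts nondegeneracy. ∎

## 6. Proof of Theorem A

Only openness remains. Let $\rho\in\mathrm{Geom}(\Gamma,G)$ preserve $M\in\mathcal M$, and let $\rho_n\to\rho$. In part (2), all these representations satisfy the eigenvalue condition. We construct the maps required by Lemma 4.3(b).

Fix $P=P_i$. Choose a normal subgroup $\Lambda\cong\mathbb Z^{p-1}$ of finite index in $P$. After replacing Λ by $m\Lambda$ for a suitable $m$, its basis elements have no negative real eigenvalue under ρ, nor under $\rho_n$ for large $n$. Let $L_n\to L$ be the corresponding logarithms.

For $x\in M$ we have $-\langle\gamma x,x\rangle\ge\cosh d(x,\gamma x)\to\infty$. So $L$ is spacelike by Lemma 5.2, and so is $L_n$ for large $n$. By Lemma 5.1, $\rho(\Lambda)$ and $\rho_n(\Lambda)$ fix pointwise unique isotropic lines $\mathbb R\xi$ and $\mathbb R\xi_n$. By uniqueness, these lines are preserved by $\rho(P)$ and $\rho_n(P)$ respectively, and we may normalize so that $\xi_n\to\xi$. Put $u=-\langle\xi,\cdot\rangle$.

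**Step 1: $u$ does not vanish on $M$.** Otherwise Λ acts properly, hence cocompactly, on $M\cap\xi^\perp\cong\mathbb R^{p-1}$. Take $x$ in this submanifold. By the Švarc–Milnor lemma and Lemma 2.1(b), applied in $\xi^\perp/\mathbb R\xi$, the quantity $-\langle\gamma x,x\rangle$ grows exponentially in $|\gamma|$ on Λ.

But take $X$ as in Lemma 5.1(b). Along lattice points at bounded distance from $\mathbb RX$, the norm $\|\rho(\gamma)\|$ grows at most polynomially. This is a contradiction.

We may therefore assume that $u>0$ on $M$. The finite group $P/\Lambda$ acts on $\mathbb R\xi$ and on $\mathbb R\xi_n$ by signs. Since $u>0$, the group $\rho(P)$ fixes ξ. So $\rho_n(P)$ fixes $\xi_n$ for large $n$.

**Step 2: $u$ is unbounded on each orbit $\Gamma x\subset M$.** Let $C$ be the closed cone of isotropic vectors η with $\langle\eta,\cdot\rangle\le0$ on $M$. For $0\neq\eta\in C$, this function has no critical point on $M$ by Lemma 2.1(c), so $\langle\eta,x\rangle<0$. By compactness, $\|\eta\|\le c|\langle\eta,x\rangle|$ on $C$ for some $c$.

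Suppose that $u$ is bounded on $\Gamma x$. Since $\Gamma\xi\subset C$, the vector ξ then lies in the invariant subspace $U$ of vectors with bounded Γ-orbit. For $\eta\in U$, the closed convex hull of $\Lambda\eta$ contains a Λ-fixed vector $\eta'$, by the Markov–Kakutani theorem. Then
$$\langle\xi,\eta\rangle=\langle\xi,\eta'\rangle=0,$$
because $\xi\in\mathfrak aV$ and $\mathfrak a\eta'=0$. So $U\cap U^\perp$ is an invariant totally isotropic subspace containing ξ. This contradicts Proposition 3.2.

**Step 3: the end is a horoball.** Choose an isotropic $\xi'$ with $\langle\xi,\xi'\rangle=-1$, and put $V'=\{\xi,\xi'\}^\perp\cong\mathbb R^{p-1,q}$. The map
$$(v,z)\longmapsto\frac1z\Big(\xi'+v+\frac{\langle v,v\rangle+z^2}2\,\xi\Big)$$
identifies $V'\times(0,\infty)$ with $\mathbb H^{p,q}\cap\{u>0\}$. In these coordinates $z=1/u$, and the metric is
$$\frac{\langle dv,dv\rangle+dz^2}{z^2}.$$
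The stabilizer of ξ preserves $z$ and acts on $V'$ by affine isometries.

Forgetting the negative coordinates of $v$ maps $M$ to the upper half-space $\mathbb H^p$ without decreasing lengths. This map is therefore a diffeomorphism. So $z:M\to(0,\infty)$ is a submersion with fibres diffeomorphic to $\mathbb R^{p-1}$. The group $P$ acts properly, hence cocompactly, on each fibre.

A submersion with compact connected fibres is a fibre bundle. Applying this to $M/P$ gives a $P$-equivariant identification $M\cong\tilde\Sigma\times(0,\infty)$, in which the inclusion has the form
$$(s,z)\mapsto(j(s,z),z).$$
Take $\Sigma_i=\{z=1\}/P$. By Step 2, $z$ takes arbitrarily small values on $\tilde K$ for every core $K$. So $\{z\le1\}\cap\tilde K$ is not $P$-cocompact, and the outer side is $M_i=\{z\ge1\}$.

**Step 4: straightening the end.** Carry out Steps 1–3 for every $i$, and let $K$ be given by Lemma 4.2. Choose $z_0>1$ so that the region $\{z\ge z_0\}$ of each $M_i$ misses $\tilde K$. The translates of these regions, indexed by $\bigsqcup\Gamma/P_i$, form a disjoint and locally finite family.

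Let τ be a smooth function with $0\le\tau'\le1$, such that $\tau(z)=z$ for $z\le z_0+1$ and τ is constant for $z\ge z_0+2$. On $M_i$ put
$$f(s,z)=\big(j(s,\tau(z)),z\big).$$
The form $f^*(\langle dv,dv\rangle+dz^2)$ is the sum of $(1-\tau'^2)dz^2$ and the pullback, under $(s,z)\mapsto(s,\tau(z))$, of the positive definite form $\langle dj,dj\rangle+dz^2$. It is therefore positive definite.

Extend $f$ equivariantly to the translates of the regions $\{z\ge z_0\}$, and by the inclusion elsewhere. This gives a ρ-equivariant spacelike immersion $f:M\to\mathbb H^{p,q}$.

**Step 5: deforming the end.** Choose $k_n\to1$ in $G$ with $k_n\xi=\xi_n$. Then $\sigma_n=k_n^{-1}\rho_n|_Pk_n$ fixes ξ, so it acts affinely on $V'$. Choose $\psi\in C_c^\infty(\tilde\Sigma)$ with $\sum_{\gamma\in P}\psi(\gamma^{-1}s)=1$, and set
$$j_n(s,z)=\sum_{\gamma\in P}\psi(\gamma^{-1}s)\,\sigma_n(\gamma)\,j(\gamma^{-1}s,\tau(z)),\qquad h_{i,n}(s,z)=k_n\cdot\big(j_n(s,z),z\big).$$
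These maps are $\rho_n|_P$-equivariant and converge to $f|_{M_i}$ in $C^\infty_{\rm loc}$. For large $n$ they are spacelike on the $P$-cocompact set $\{1\le z\le z_0+2\}$.

For $z\ge z_0+2$, the map $j_n$ does not depend on $z$. The induced metric there is $(g_n+dz^2)/z^2$, where $g_n$ is a Riemannian metric on the compact manifold $\tilde\Sigma/P$. So $h_{i,n}$ is spacelike and induces a complete metric on $E_i$.

By Lemma 4.3(b), $\rho_n\in\mathrm{Geom}(\Gamma,G)$ for large $n$. ∎

## 7. Lattices

*Proof of the Corollary.* Let $\Gamma'\subset\Gamma$ be torsion-free of finite index. Theorem A applies to $\mathbb H^p/\Gamma'$ with its cusps truncated. The inclusion is geometric, since it preserves a totally geodesic $\mathbb H^p$. So every ρ in its component is discrete and faithful on $\Gamma'$. Hence ρ is discrete with finite kernel. The kernel is trivial, because a lattice in $\mathrm{SO}_0(p,1)$ has no nontrivial finite normal subgroup.

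Cusp subgroups are undistorted in Γ. So the polynomial growth found in Step 1 of §6 shows that ρ is not a quasi-isometric embedding when Γ is non-uniform.

For Zariski density we use Johnson–Millson bending [JM]; compare the appendix of [BK] for closed manifolds. Let Γ be the group of integer matrices in $\mathrm{SO}_0(p,1)$ congruent to the identity modulo $m$, where $m\ge\max(3,q)$. This is a non-uniform lattice. Put
$$v_j=(1,j,0,\dots,0,j)\in\mathbb Z^{p,1},\qquad1\le j\le q.$$
Then $\langle v_i,v_j\rangle=1$ for all $i,j$, and the vectors $\pm v_j$ are distinct modulo $m$. Any two vectors of $\bigcup_j\Gamma v_j$ thus have nonzero integer product. So the hyperplanes orthogonal to them are pairwise disjoint. They form a locally finite family of cooriented *walls*, of $q$ types, which cut $\mathbb H^p$ into *chambers*.

Let $y_1,\dots,y_q$ be an orthonormal basis of $\mathbb R^{0,q}$, and identify $\mathfrak{so}(V)$ with $\wedge^2V$. Fix a chamber $C_0$. For a chamber $C$, let $g_t(C)$ be the ordered product of the elements $\exp(\pm t\,v\wedge y_j)$ over the walls $v^\perp$, $v\in\Gamma v_j$, crossed on the way from $C_0$ to $C$. The sign records the direction of crossing. Then
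$$\rho_t(\gamma)=g_t(\gamma C_0)\,\gamma$$
is a path of representations starting at the inclusion. On the stabilizer of $C$, it is conjugation by $g_t(C)$.

Each chamber has at least two walls, since the limit set of Γ is the whole sphere. The stabilizer of a wall preserves the adjacent chambers and is a lattice in a copy of $\mathrm{SO}(p-1,1)$. By Borel density and maximality of $\mathfrak{so}(p-1,1)$, each chamber stabilizer is Zariski dense in $\mathrm{SO}(p,1)$.

Fix $t\ne0$, and let $\mathfrak h$ be the Lie algebra of the Zariski closure of $\rho_t(\Gamma)$. It contains $\mathrm{Ad}(g_t(C))\,\mathfrak{so}(p,1)$ for every $C$. Let $Y=\{y\in\mathbb R^{0,q}:\mathbb R^{p,1}\wedge y\subset\mathfrak h\}$. Taking brackets gives $\mathfrak{so}(\mathbb R^{p,1}\oplus Y)\subset\mathfrak h$.

Suppose that $Y\neq\mathbb R^{0,q}$. Travel from $C_0$ until first reaching a wall $v^\perp$ whose type $j$ has $y_j\notin Y$. The earlier factors lie in the Zariski closure. So $\mathfrak h$ contains $\mathrm{Ad}(\exp(\pm t\,v\wedge y_j))\,\mathfrak{so}(p,1)$. In particular it contains $w\wedge(\cosh t\,v\pm\sinh t\,y_j)$, and hence $w\wedge y_j$, for every $w\in\mathbb R^{p,1}$ orthogonal to $v$. Irreducibility of $\mathbb R^{p,1}$ gives $y_j\in Y$, a contradiction. Thus $\mathfrak h=\mathfrak{so}(V)$. ∎

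**Proposition 7.1.** *For $3\le p\le8$ there is a non-uniform torsion-free lattice $\Gamma\subset\mathrm{SO}_0(p,1)$ such that, for all large $q$, the component of the inclusion in $\mathrm{Hom}(\Gamma,\mathrm{SO}(p,q+1))$ contains non-faithful representations arbitrarily close to the inclusion.*

*Proof.* In these dimensions there is a noncompact right-angled polytope of finite volume in $\mathbb H^p$ [PV]. Let $v_1,\dots,v_r$ be its unit normals. Number them so that facets $1$ and $2$ are opposite at an ideal vertex, which gives $\langle v_1,v_2\rangle=-1$. Let $q\ge r-2$.

For small $\theta\ge0$, deform $v_1,v_2$ continuously to unit vectors $w_1,w_2$ with $\langle w_1,w_2\rangle=-\cos\theta$. For $j\ge3$, deform $v_j$ continuously to a vector $v_j'$ that is orthogonal to $w_a$ whenever facet $j$ is adjacent to facet $a\in\{1,2\}$. Both choices are possible because $v_1,v_2$ are linearly independent.

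Let $A$ be the symmetric matrix indexed by $i,j\ge3$, with entry $\langle v_i',v_j'\rangle$ for adjacent facets $i\neq j$ and $0$ otherwise. Then $A\to0$ as $\theta\to0$. The columns of $(A+\|A\|I)^{1/2}$ give vectors $u_j\in\mathbb R^{0,q}$, continuous in θ and vanishing at $\theta=0$, with $\langle u_i,u_j\rangle=-A_{ij}$ for $i\ne j$. Put $w_j=v_j'+u_j$.

The vectors $w_1,\dots,w_r$ are spacelike, and those of adjacent facets are orthogonal. The reflections in them therefore define a path of representations of the reflection group, starting at the inclusion. The product of the first two generators has infinite order, and it is sent to a rotation of angle $2\theta$. Take $\theta=\pi/m$ with $m$ large, and restrict to a torsion-free orientation-preserving subgroup of finite index. ∎
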